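# Explicit Reed–Solomon Codes that Achieve List-Decoding Capacity over Fields of Polynomial Size

Claude

*Autonomous unpublished manuscript*

*Abstract*—In this paper the list decoding of Reed–Solomon (RS) codes is considered. A long code of rate $R$ can correct at most a fraction $\frac{L}{L+1}(1-R)$ of errors with lists of size $L$. RS codes with random evaluation points approach this limit, but the explicit evaluation points known to reach it need fields whose size is doubly exponential in the length $n$. Here the evaluation points are split into threads that lie in linearly disjoint subfields, and a list is analyzed by stacking conjugates of its codeword differences into a nonsingular matrix. For every $L$ and $\varepsilon>0$, and in every characteristic, this gives explicit RS codes that correct a fraction $\frac{L}{L+1}(1-R-\varepsilon)$ of errors with lists of size $L$, over fields of size polynomial in $n$. A second construction comes within $L/2$ errors of the limit using symbols of polynomially many bits, and meets it exactly for $L=2$. The results concern the list size; no decoding algorithm is given.

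## I. INTRODUCTION

We consider RS codes of length $n$, dimension $k$ and rate $R=k/n$. In list decoding, the receiver outputs every codeword within a given distance of the received word. Any RS code has short lists up to the Johnson radius $1-\sqrt R$ [2], whereas capacity is $1-R$. Between these two radii the list size depends on the evaluation points [3].

Shangguan and Tamo [4] proved the generalized Singleton bound, which limits the radius for list size $L$ to essentially $\frac{L}{L+1}(1-R)$. Generic evaluation points attain it [5], and random points approach it over fields of quadratic [6] and even linear [7] size. Finding such points explicitly is a well-known open problem [4]–[7]. At constant rate, the explicit choices in [4], [8], [9] need doubly exponential fields, so that a symbol has exponentially many bits. Efficient explicit constructions are known for folded RS codes [10], [11] and for subcodes of RS codes [12], [13]. We also recall, without having been able to consult them, 2026 announcements by Brakensiek, Chen, Putterman, Zhang and Zheng and by Jeronimo. These reach capacity for arbitrary evaluation points over prime fields, with lists of size polynomial in $n$. No result for arbitrary points can give the list size obtained here (Example 1).

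Our approach resembles an idea from space-time coding. Natarajan and Rajan [1] certify a feedback scheme by stacking several difference matrices and showing that the stack is nonsingular. Following the threaded architecture of [14], they secure this by attaching algebraically independent numbers to different threads of the codeword. We also use threads and nonsingular stacks, with the following results.

- We state a sufficient condition for list decodability in terms of partitions of a list (Theorem 1, Section II-C). This step is adapted from Chen and Zhang [11].
- Placing the threads in linearly disjoint subfields, we construct explicit RS codes that come within $\varepsilon n$ errors of the generalized Singleton bound over fields of size $n^{O_{L,\varepsilon}(1)}$ (Theorem 2 and Corollary 1, Section III-B). To our knowledge, these are the first explicit RS codes over polynomial-size fields that achieve capacity with a list size independent of $n$.
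- Using one element of large degree in place of a transcendental number, we construct RS codes that come within $L/2$ errors of the bound, in time polynomial in both $n$ and $L$. For $L=2$ they attain it (Theorem 3 and Corollary 2, Section III-C).

Several tools come from other work. Counting the roots of a stacked determinant is the method of [15], and Frobenius conjugates of a message were used for decoding in [12]. Evaluation points from subfields of distinct prime degrees were used for node repair in [16]. The differentiation argument in Appendix C is modeled on the proof of the Grauert–Mülich theorem [17]. Section IV compares the new codes with earlier ones, and Section V lists open questions.

*Notation:* $\mathbb F_q$ is the field with $q$ elements, and $z^+=\max(z,0)$. Field automorphisms act on polynomials and rational functions in $x$ through their coefficients. For a power series $P$ in $t$, $P_0$ is its value at $t=0$ and $\operatorname{ord}P$ is its order in $t$. The order of a vector is the least order of its entries.

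## II. LIST DECODABILITY: THE LIMIT, AND A SUFFICIENT CONDITION

### A. Code Model

*Definition 1:* Let $\alpha_1,\dots,\alpha_n$ be distinct elements of a finite field $\mathbb F$. The *RS code* of dimension $k$ consists of the words $(f(\alpha_1),\dots,f(\alpha_n))$ with $f\in\mathbb F[x]$ and $\deg f<k$.

We identify a codeword with its polynomial. For $\mathbf y\in\mathbb F^n$, let $\operatorname{agr}(f,\mathbf y)$ be the number of $i$ with $f(\alpha_i)=y_i$. A code is *$(e,L)$-list decodable* if every Hamming ball of radius $e$ contains at most $L$ codewords.

*Example 1:* This example is standard. Let the evaluation points be the $n$-th roots of unity, with $n=sb$ and $k=ub+1$. For each set $Z$ of $u+1$ roots of unity of order dividing $s$, the polynomial
$$x^{(u+1)b}-\prod_{\zeta\in Z}(x^b-\zeta)$$
is a codeword. It agrees with the word $(\alpha_i^{(u+1)b})_i$ in $k-1+n/s$ places. At a gap of about $1/s$ from capacity, this code therefore has a list of size $\binom{s}{u+1}$, which is exponential in $s$. ∎

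### B. The Generalized Singleton Bound

By [4], if $|\mathbb F|>L$ and a code with $|\mathbb F|^k$ codewords is $(e,L)$-list decodable, then
$$\left\lfloor \frac{(L+1)e}{L}\right\rfloor\le n-k. \tag{1}$$
We measure the distance from this bound as follows.

*Definition 2:* An RS code has *slack at most $\eta$ at list size $L$* if, for all distinct codewords $f_0,\dots,f_L$ and all $\mathbf y$,
$$\sum_{a=0}^{L}\operatorname{agr}(f_a,\mathbf y)\le n+L(k-1+\eta).$$

*Lemma 1:* Such a code is $\left(\frac{L}{L+1}(n-k-\eta),L\right)$-list decodable.

*Proof:* Any $L+1$ codewords in a ball of this radius would have total agreement at least $n+L(k+\eta)$ with its center. ∎

### C. A Sufficient Condition

Given distinct codewords $f_0,\dots,f_\ell$ and a word $\mathbf y$, put
$$T_i=\{a: f_a(\alpha_i)=y_i\}.$$
For a partition of $\{0,\dots,\ell\}$, let $s_i$ be the number of parts that meet $T_i$. We call $\sum_i(s_i-1)^+$ the *cross weight* of the partition.

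*Theorem 1:* Suppose that for all $1\le\ell\le L$, all distinct $f_0,\dots,f_\ell$ and all $\mathbf y$, there are $w\ge1$ and a partition into $w+1$ nonempty parts with cross weight at most $w(k-1+\eta)$. Then the code has slack at most $\eta$ at list size $L$.

*Proof:* We show by induction on $\ell$ that $\sum_i(|T_i|-1)^+\le\ell(k-1+\eta)$. The case $\ell=0$ is trivial. For a partition into parts $J$,
$$(|T_i|-1)^+=(s_i-1)^++\sum_J(|T_i\cap J|-1)^+ .$$
Sum over $i$, apply the induction hypothesis to each part, and use $w+\sum_J(|J|-1)=\ell$. Finally, the total agreement is $\sum_i|T_i|\le n+\sum_i(|T_i|-1)^+$. ∎

We will use partitions of one kind. Let $z_0=0,z_1,\dots,z_\ell$ span a $w$-dimensional vector space, and choose an ordered basis from among them. The *level* of $a$ is the position of the last nonzero coordinate of $z_a$, and is $0$ if $z_a=0$. The levels divide $\{0,\dots,\ell\}$ into $w+1$ nonempty parts. If $a_1,\dots,a_s$ have increasing levels, the differences $z_{a_e}-z_{a_1}$, $2\le e\le s$, are in echelon form and hence linearly independent.

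## III. NEW EXPLICIT REED–SOLOMON CODES

Section III-A collects the algebra that we need. The two constructions follow in Sections III-B and III-C.

### A. Preliminaries

An irreducible polynomial of degree $m$ over a prime field $\mathbb F_p$ can be found deterministically in time polynomial in $p$ and $m$ [18]. The subfields of the resulting extension are then found by linear algebra.

*Lemma 2:* Let $\mathbf S$ be a square matrix over $\mathbb F[x]$. If $\mathbf S(\alpha)$ has nullity $\nu$, then $(x-\alpha)^\nu$ divides $\det\mathbf S$.

*Proof:* After constant invertible column operations, $\nu$ columns vanish at $\alpha$. ∎

Let $p_1<\dots<p_r$ be primes, $m=p_1\cdots p_r$ and $\mathbb F=\mathbb F_{q^m}$. The Galois group $G$ of $\mathbb F/\mathbb F_q$ is generated by elements $\sigma_1,\dots,\sigma_r$ of orders $p_1,\dots,p_r$. The automorphism $\sigma_j$ fixes $\mathbb F_{q^{p_{j'}}}$ pointwise for every $j'\ne j$, and the fixed field of $G$ in $\mathbb F(x)$ is $\mathbb F_q(x)$. For $\mathbf e\in\mathbb Z_{\ge0}^r$, write $\sigma^{\mathbf e}=\sigma_1^{e_1}\cdots\sigma_r^{e_r}$.

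The next lemma shows that a nonsingular stack can be built from conjugates that each involve few of the $\sigma_j$.

*Lemma 3:* Let $g_1,\dots,g_w\in\mathbb F(x)$ be linearly independent over $\mathbb F_q(x)$. There is a set $\mathcal E$ of $w$ exponent vectors, each with at most $\log_2w$ nonzero entries, such that the matrix
$$\mathbf S=[\sigma^{\mathbf e}g_u]_{\mathbf e\in\mathcal E,\ 1\le u\le w}$$
is nonsingular.

*Proof:* Consider the rows $(\sigma^{\mathbf e}g_1,\dots,\sigma^{\mathbf e}g_w)$ for all $\mathbf e$. The vectors annihilated by all these rows form a $G$-stable subspace of $\mathbb F(x)^w$. Its reduced echelon basis is unique, so it is fixed by $G$ and has entries in $\mathbb F_q(x)$. By the independence of the $g_u$, the subspace is zero. Hence the rows span $\mathbb F(x)^w$.

Order the exponent vectors lexicographically. Let $\mathcal E$ consist of those whose row is not in the span of the earlier rows. Then $|\mathcal E|=w$ and $\mathbf S$ is nonsingular.

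Applying $\sigma_j$ to a linear relation shows that if $\mathbf e\notin\mathcal E$, then increasing $e_j$ by one gives another vector outside $\mathcal E$. Thus $\mathcal E$ is closed under decreasing entries. A member with $s$ nonzero entries therefore forces $2^s\le w$. ∎

### B. New Codes over Fields of Polynomial Size

Let $b=\lceil n/r\rceil$ and $q\ge b$, and suppose that no $p_j$ equals the characteristic. Choose $\beta_j\in\mathbb F_{q^{p_j}}\setminus\mathbb F_q$ for each $j$, and a set $A\subseteq\mathbb F_q$ of size $b$. The *$j$-th thread* is $\beta_j+A$. The evaluation points are any $n$ elements of
$$(\beta_1+A)\cup(\beta_2+A)\cup\dots\cup(\beta_r+A). \tag{2}$$

We use two properties of these points.

- **(P1)** If $e_j=0$, then $\sigma^{\mathbf e}$ fixes every point of the $j$-th thread.
- **(P2)** A nonzero polynomial of degree $D$ over $\mathbb F_q$ vanishes at no more than $D/p_1$ evaluation points.

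Property (P1) follows from Section III-A. For (P2), note that the points of the $j$-th thread have degree $p_j$ over $\mathbb F_q$. Their traces from $\mathbb F_{q^{p_j}}$ to $\mathbb F_q$ are $\operatorname{Tr}\beta_j+p_ja$, $a\in A$, which are distinct. So all evaluation points have different minimal polynomials, each of degree at least $p_1$.

We first illustrate how the two properties complement each other.

*Example 2:* Take three distinct codewords $0,f_1,f_2$. If $f_1/f_2\notin\mathbb F_q(x)$, then some $\sigma_j$ moves this ratio, and
$$\det\begin{bmatrix}f_1&f_2\\ \sigma_jf_1&\sigma_jf_2\end{bmatrix}$$
is a nonzero polynomial of degree at most $2(k-1)$. By (P1), it vanishes at every evaluation point outside the $j$-th thread at which two of the three codewords coincide. So there are at most $2(k-1)+b$ such points in all.

If $f_1/f_2\in\mathbb F_q(x)$, then apart from the common zeros of $f_1$ and $f_2$, a coincidence is a point at which the ratio equals $0$, $1$ or $\infty$. By (P2), there are at most $3(k-1)/p_1$ of these. ∎

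*Theorem 2:* For all $k\le n$ and $L\ge1$, the RS code with evaluation points (2) has slack at most
$$\eta=b\log_2L+\frac{L^2(k-1)}{p_1}$$
at list size $L$.

*Proof:* See Appendix A. ∎

*Corollary 1:* Let $L\ge1$, $0<\varepsilon<1$ and $r=\lceil4\varepsilon^{-1}\log_2(2L)\rceil$. For every $n\ge r$ and every prime power $q\ge n$, there are an integer $m\le(2L/\varepsilon)^{O(r)}$ and $n$ explicit points of $\mathbb F_{q^m}$ with the following property. For every $k$, the RS code of rate $R=k/n$ on these points is
$$\left(\tfrac{L}{L+1}(1-R-\varepsilon)n,\ L\right)\text{-list decodable.}$$
The field and the points are computed deterministically in time polynomial in $q$ and $m$.

*Proof:* Let $p_1,\dots,p_r$ be the $r$ smallest primes that are at least $2L^2/\varepsilon$ and differ from the characteristic. By Chebyshev's estimate, each is at most $(2L/\varepsilon)^{O(1)}$. Since $b\le2n/r$, both terms of $\eta$ in Theorem 2 are at most $\varepsilon n/2$. Now apply Lemma 1. ∎

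Taking $q$ to be the power of two in $[n,2n)$ gives a field of size at most $(2n)^m$, with $m$ independent of $n$. With $L=\lceil1/\varepsilon\rceil$, the relative radius is at least $1-R-2\varepsilon$, so the codes achieve capacity.

### C. New Codes with Slack Independent of the Length

*1) Construction:* Let $2\le k\le n$ and $L\ge1$. Put $E=L(k-1)+\binom L2$, and choose a prime $d$ with $E<d\le2E$. Set
$$N=E(2d+1),\qquad M=\tbinom L2N+L,\qquad m=Lk^2M .$$
Let $p$ be the least prime greater than $\max(n+1,N)$. Over $\mathbb F_p$, define
$$\varphi(x)=(1+x)^{d-1}\bigl(1-(d-1)x\bigr),\qquad c=\tfrac12d(d-1).$$
Then $c\ne0$ and $\varphi'(x)=-2cx(1+x)^{d-2}$, so $\varphi'(i)\ne0$ for $i=1,\dots,n$. By Hensel's lemma, there is a unique $\xi_i\in\mathbb F_p[[t]]$ with
$$\varphi(\xi_i)=(1+t)\varphi(i),\qquad \xi_i(0)=i. \tag{3}$$
Let $\tilde\xi_i$ be its truncation modulo $t^M$, and let $\gamma$ have degree $m$ over $\mathbb F_p$. The evaluation points are
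$$\alpha_i=\tilde\xi_i(\gamma)\in\mathbb F_{p^m},\qquad i=1,\dots,n. \tag{4}$$
They are distinct, because the $\tilde\xi_i$ are distinct polynomials of degree less than $m$. The construction takes time polynomial in $n$ and $L$, and $m=O(L^5k^2(k+L)^2)$.

*2) The stacking operator:* The role of the $\sigma_j$ is now played by the derivation
$$\mathcal D=2cx(1+t)\,\partial_t-(1+x)\bigl(1-(d-1)x\bigr)\,\partial_x .$$
On $\mathbb F_p[[t]][x]$, it raises the degree in $x$ by at most one and lowers the order in $t$ by at most one. Direct calculation gives
$$\mathcal D\bigl(\varphi(x)/(1+t)\bigr)=0. \tag{5}$$
Differentiating (3) gives $2c\xi_i(1+t)\xi_i'=-(1+\xi_i)(1-(d-1)\xi_i)$. This says that $\mathcal D(x-\xi_i)$ vanishes at $x=\xi_i$. Hence, for the ideals of $\mathbb F_p[[t]][x]$ with the indicated generators,
$$\mathcal D\,(x-\xi_i,\ t^{s})\subseteq(x-\xi_i,\ t^{s-1})\qquad(s\ge1). \tag{6}$$

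The invariant in (5) has degree $d$ in $x$. The next lemma excludes invariants of small degree, even approximate ones.

*Lemma 4:* Let $P,Q\in\mathbb F_p[[t]][x]$ have degree at most $E$ in $x$, with $Q_0\ne0$. If $Q\,\mathcal DP\equiv P\,\mathcal DQ\pmod{t^N}$, then $P_0/Q_0$ is constant.

*Proof:* See Appendix B. ∎

*Theorem 3:* The RS code of dimension $k$ with evaluation points (4) has slack at most $(L-1)/2$ at list size $L$.

*Proof:* See Appendix C. ∎

*Corollary 2:* For $L=2$, no three distinct codewords of this code have total distance at most $2(n-k)$ from one word. Its field has size $n^{O(k^4)}$.

*Proof:* The total agreement is at most $n+2k-1$. Moreover, $p=n^{O(1)}$ and $m=O(k^4)$. ∎

This is the exact form of the generalized Singleton bound for $L=2$. In the terminology of higher-order MDS codes, the dual code is MDS(3) [5].

## IV. COMPARISON WITH KNOWN CODES

Table I compares the guarantees for constant rate and fixed $L$. The last column gives the number of errors by which the radius falls short of $\frac{L}{L+1}(n-k)$.

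TABLE I
CODES THAT APPROACH THE GENERALIZED SINGLETON BOUND

| Reference | Code | Explicit | Alphabet size | Shortfall |
|---|---|---|---|---|
| [5] | RS | No | $2^{O(n)}$ | $0$ |
| [6] | RS | No | $O(n^2)$ | $\varepsilon n$ |
| [7] | RS | No | $O(n)$ | $\varepsilon n$ |
| [4], [8] ($L=2$); [9] | RS | Yes | doubly exponential | $0$ |
| [11] | Folded RS | Yes | $n^{O(1)}$ | $\varepsilon n$ |
| Corollary 1 | RS | Yes | $n^{O(1)}$ | $\varepsilon n$ |
| Theorem 3 | RS | Yes | $2^{n^{O(1)}}$ | at most $(L-1)/2$ |
| Corollary 2 ($L=2$) | RS | Yes | $2^{n^{O(1)}}$ | $0$ |

At relative radius $1-R-\delta$, where $0<\delta\le1-R$, Corollary 1 with a sufficiently small $\varepsilon$ gives list size $\lfloor(1-R)/\delta\rfloor$. By (1), long codes need list size at least $(1-R)/\delta-1$.

The exponent $m$ in Corollary 1 is large. For $L=\lceil1/\varepsilon\rceil$, our bound on it is exponential in $\varepsilon^{-1}\log^2(2/\varepsilon)$. In Corollary 2 an exponentially large field cannot be avoided, since MDS(3) codes of constant rate require one [9].

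## V. CONCLUSION

We have constructed explicit RS codes over fields of polynomial size that achieve list-decoding capacity and approach the generalized Singleton bound at every fixed list size. The evaluation points are translates of one set by elements of linearly disjoint subfields. A second construction reduces the shortfall to fewer than $L/2$ errors, with symbols of polynomially many bits. The following questions remain open in this work.

- Can the codes of Corollary 1 be decoded to the stated radius in polynomial time, in particular in characteristic two?
- Can the exponent $m$ be made polynomial in $L/\varepsilon$, and is there an analogue over prime fields?
- Can the bound be met exactly for $L\ge3$ by a polynomial-time construction?

## APPENDIX A
## PROOF OF THEOREM 2

We verify the condition of Theorem 1. Let $f_0,\dots,f_\ell$ be distinct codewords, with $1\le\ell\le L$. Subtracting $f_0$ from the codewords and from $\mathbf y$ does not change the sets $T_i$, so we assume $f_0=0$.

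Let $w$ be the dimension of the span of the $f_a$ over $\mathbb F_q(x)$. Choose a basis $g_1,\dots,g_w$ from among them, and write
$$f_a=\sum_{u=1}^wc_{a,u}\,g_u,\qquad c_{a,u}\in\mathbb F_q(x).$$
Put $\mathbf c_a=(c_{a,1},\dots,c_{a,w})^T$, and partition $\{0,\dots,\ell\}$ by level as in Section II-C. For $a\neq0$, call the last nonzero entry of $\mathbf c_a$ its *pivot*.

Let $\mathbf S$ be the matrix of Lemma 3, and let $\Delta=\det\mathbf S$. This is a nonzero polynomial of degree at most $w(k-1)$. Since $G$ fixes the $c_{a,u}$,
$$\mathbf S\,\mathbf c_a=(\sigma^{\mathbf e}f_a)_{\mathbf e\in\mathcal E}. \tag{7}$$

*Exceptional points.* By Cramer's rule, each $\Delta c_{a,u}$ is a polynomial of degree at most $w(k-1)$. Write the $c_{a,u}$ in lowest terms over $\mathbb F_q$; they remain in lowest terms over $\mathbb F$. Their least common denominator divides $\Delta$, and the numerator of $c_{a,u}$ divides $\Delta c_{a,u}$. So this denominator and the numerators of the pivots are nonzero polynomials over $\mathbb F_q$ of degree at most $w(k-1)$.

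Call an evaluation point *exceptional* if it is a root of one of these polynomials. The $w$ basis elements have pivot $1$. Hence, by (P2), the number of exceptional points is at most
$$(\ell-w+1)\,\frac{w(k-1)}{p_1}\le\frac{L^2(k-1)}{p_1}.$$
Each contributes at most $w$ to the cross weight.

*The remaining points.* Let $\nu_j$ be the number of $\mathbf e\in\mathcal E$ with $e_j\ne0$. By Lemma 3, $\sum_j\nu_j\le w\log_2w$.

Let $\alpha_i$ be a non-exceptional point of the $j$-th thread with $s=s_i\ge2$. Choose $a_1,\dots,a_s\in T_i$ of increasing levels. The vectors
$$\mathbf z_h=\mathbf c_{a_h}(\alpha_i)-\mathbf c_{a_1}(\alpha_i),\qquad h=2,\dots,s,$$
are well defined. They are linearly independent over $\mathbb F$, because no pivot vanishes at $\alpha_i$.

If $e_j=0$, then $\sigma^{\mathbf e}$ fixes $\alpha_i$ by (P1). By (7), the entry of $\mathbf S(\alpha_i)\mathbf z_h$ indexed by such an $\mathbf e$ is
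$$\bigl(\sigma^{\mathbf e}(f_{a_h}-f_{a_1})\bigr)(\alpha_i)=\sigma^{\mathbf e}\bigl(f_{a_h}(\alpha_i)-f_{a_1}(\alpha_i)\bigr)=0 .$$
Thus $\mathbf S(\alpha_i)$ maps a space of dimension $s-1$ into a space of dimension $\nu_j$, and its nullity is at least $s-1-\nu_j$. By Lemma 2, $s_i-1$ is at most $\nu_j$ plus the multiplicity of $\alpha_i$ as a root of $\Delta$.

Each thread has at most $b$ points. Summing over all evaluation points, the cross weight is at most
$$\deg\Delta+b\sum_j\nu_j+\frac{wL^2(k-1)}{p_1}\ \le\ w\left(k-1+b\log_2L+\frac{L^2(k-1)}{p_1}\right).$$
Theorem 1 now gives the result. ∎

## APPENDIX B
## PROOF OF LEMMA 4

Suppose that $H=P_0/Q_0$ is not constant. Exchanging $P$ and $Q$ if necessary, assume that $H$ has no pole at $x=0$.

Since $\varphi=1-cx^2+\cdots$ and $p$ is odd, there is a series $v=x+O(x^2)$ with $\varphi=1-cv^2$. Write $x=X(v)$ for its inverse, and expand
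$$H(X(v))=\sum_{j\ge0}\rho_jv^j .$$

*Step 1: there is an odd $e\le2dE$ with $\rho_e\ne0$.* Let $\iota=X(-v)\in\mathbb F_p[[x]]$. Then $\varphi(\iota)=\varphi(x)$ and $\iota\ne x$.

The degree of $\mathbb F_p(x)$ over $\mathbb F_p(\varphi,H)$ divides both the prime $d$ and $\deg H$. Since $1\le\deg H\le E<d$, these two fields are equal. The substitution $x\mapsto\iota$ fixes $\varphi$ but not $x$, so $H(\iota)\ne H(x)$.

Write $H=H_1/H_2$ in lowest terms, so that $H_2(0)\ne0$. The function
$$g=H_1(x)H_2(\iota)-H_1(\iota)H_2(x)$$
is a nonzero element of $\mathbb F_p(x,\iota)$, a field of degree at most $d$ over $\mathbb F_p(x)$. The equation $\varphi(\iota)=\varphi(x)$ shows that $\iota$ and $x$ have the same pole divisor in this field. Hence the pole divisor of $g$ has degree at most $2dE$, and $g$ vanishes to order at most $2dE$ in $\mathbb F_p[[x]]$.

Since $H(x)-H(\iota)=2\sum_{j\text{ odd}}\rho_jv^j$, the claim follows. Let $e$ be the least odd index with $\rho_e\ne0$.

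*Step 2: solving the differential equation.* Put $z=t/(cv^2)$, and regard $B=\mathbb F_p[[v,z]]$ as a subring of $\mathbb F_p((x))[[t]]$. It contains $B_0=\mathbb F_p[[v,t]]$. In every element of $B_0$, the coefficient of $v^a$ is a polynomial in $z$ of degree at most $a/2$. Define
$$Y=v(1+z)^{1/2}(1+t)^{-1/2}\in B,\qquad \hat x=X(Y).$$
Then $\hat x\equiv x\pmod t$ and
$$\varphi(\hat x)=1-cY^2=\frac{\varphi(x)}{1+t}.$$
By (5), $\mathcal D\hat x=0$, and hence $\mathcal DH(\hat x)=0$.

The series $W=P/Q-H(\hat x)$ vanishes at $t=0$ and satisfies $\mathcal DW\equiv0\pmod{t^N}$. If $W$ had order $j$ with $1\le j\le N<p$, then $\mathcal DW$ would have order exactly $j-1<N$. Therefore $W\equiv0\pmod{t^{N+1}}$. In $B$, this reads
$$Q\sum_j\rho_jY^j\equiv P\pmod{z^{N+1}}. \tag{8}$$

*Step 3: isolating one term.* We have $Y^2=(v^2+t/c)/(1+t)\in B_0$, and also $P,Q\in B_0$. Thus (8) shows that $Q\sum_{j\text{ odd}}\rho_jY^j$ is congruent modulo $z^{N+1}$ to an element of $B_0$.

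Write $Q=v^aU(z)+O(v^{a+1})$ with $U\ne0$. Then $\deg U\le a/2$. Also $a\le E$, because $Q_0$ is a nonzero polynomial of degree at most $E$. Comparing coefficients of $v^{a+e}$ gives
$$\rho_eU(z)(1+z)^{e/2}\equiv V(z)\pmod{z^{N+1}}$$
for a polynomial $V$ of degree at most $(a+e)/2$.

The polynomial $\rho_e^2U^2(1+z)^e-V^2$ is divisible by $z^{N+1}$ and has degree at most $a+e\le N$. Hence it is zero. But its first term has a root of odd multiplicity at $z=-1$, and so is not a square. This contradiction proves the lemma. ∎

## APPENDIX C
## PROOF OF THEOREM 3

We again verify the condition of Theorem 1. Let $f_0=0,f_1,\dots,f_\ell$ be distinct codewords, with $1\le\ell\le L$.

*Step 1: replacing $\gamma$ by $t$.* Put $h_0=0$, and consider the linear equations
$$h_a(\tilde\xi_i)=h_{a'}(\tilde\xi_i)\qquad(1\le i\le n;\ a,a'\in T_i)$$
in the $\ell k$ coefficients of polynomials $h_1,\dots,h_\ell$ of degree less than $k$. The coefficient matrix has entries in $\mathbb F_p[t]$ of degree at most $(k-1)(M-1)$. So each of its $\ell k\times\ell k$ minors has degree less than $m$.

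At $t=\gamma$ the system has the nonzero solution $(f_1,\dots,f_\ell)$. Hence these minors vanish at $\gamma$, and therefore vanish identically. We obtain a solution $\mathbf h=(h_1,\dots,h_\ell)\in\mathbb F_p[t,x]^\ell$ that is not divisible by $t$.

*Step 2: stacking.* Let $\mathbf h^{(j)}=\mathcal D^{j-1}\mathbf h$, with $h^{(j)}_0=0$. Its degree in $x$ is at most $k-2+j$. By (6),
$$h^{(j)}_a-h^{(j)}_{a'}\in(x-\xi_i,\ t^{M-j+1})\qquad(a,a'\in T_i,\ j\le\ell). \tag{9}$$
Let $\omega_j=\mathbf h^{(1)}\wedge\dots\wedge\mathbf h^{(j)}$ be the vector of $j\times j$ minors of the first $j$ rows of the stack, and let $\mu_j=\operatorname{ord}\omega_j$. For $j\le\ell$, these minors have degree at most $j(k-1)+\binom j2\le E$ in $x$. With $\omega_0=1$, we have $\mu_0=\mu_1=0$ and $\mu_{\ell+1}=\infty$.

Let $w\ge1$ be the least index with
$$\mu_{w+1}-2\mu_w+\mu_{w-1}\ge N. \tag{10}$$
Then $w\le\ell$ and
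$$\mu_w\le\tbinom w2N<M-w+1. \tag{11}$$

*Step 3: the leading term has constant direction.* Over the valuation ring $\mathbb F_p(x)[[t]]$, a change of basis puts $\mathbf h^{(1)},\dots,\mathbf h^{(w+1)}$ in triangular form. Such a change preserves the orders of exterior products. The $j$-th diagonal entry has order $\mu_j-\mu_{j-1}$; if $w=\ell$, the last diagonal entry is taken to be zero. It follows that
$$\mathcal D\omega_w=\omega_{w-1}\wedge\mathbf h^{(w+1)}=\theta\,\omega_w+\omega',\qquad \operatorname{ord}\omega'\ge\mu_{w-1}+\mu_{w+1}-\mu_w,$$
for some scalar $\theta\in\mathbb F_p(x)((t))$.

For any two entries $P,Q$ of $t^{-\mu_w}\omega_w$, this and (10) give $Q\,\mathcal DP\equiv P\,\mathcal DQ\pmod{t^N}$. Fix an entry $Q$ with $Q_0\ne0$. By Lemma 4,
$$(t^{-\mu_w}\omega_w)_0=Q_0(x)\,\Omega \tag{12}$$
for a nonzero constant vector $\Omega$. The Plücker relations hold for $\omega_w$, and hence for $\Omega$. So $\Omega$ is the Plücker vector of a $w$-dimensional subspace $\mathcal U\subseteq\mathbb F_p^\ell$.

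*Step 4: counting.* Let $z_1,\dots,z_\ell$ be the coordinate functionals on $\mathbb F_p^\ell$, and let $z_0=0$. Their restrictions span the dual of $\mathcal U$. Partition $\{0,\dots,\ell\}$ into $w+1$ parts by the levels of these restrictions.

Suppose that $T_i$ meets $s\ge2$ parts, and choose $a_1,\dots,a_s\in T_i$ of increasing levels. The $s-1$ functionals $z_{a_e}-z_{a_1}$, $2\le e\le s$, are independent on $\mathcal U$. Complete them to $w$ functionals $\lambda_1,\dots,\lambda_w$ over $\mathbb F_p$ that are independent on $\mathcal U$, and put
$$\Gamma=\det\bigl[\lambda_u(\mathbf h^{(j)})\bigr]_{u,j=1}^w .$$
By (12), $\Gamma=t^{\mu_w}(\kappa\,Q_0+O(t))$ for some nonzero $\kappa\in\mathbb F_p$.

By (9), $s-1$ rows of this determinant have all their entries in $(x-\xi_i,\ t^{M-w+1})$. Hence the remainder of $\Gamma$ on division by the monic polynomial $(x-\xi_i)^{s-1}$ is divisible by $t^{M-w+1}$. Divide by $t^{\mu_w}$ and set $t=0$. By (11), $(x-i)^{s-1}$ divides $Q_0$.

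The elements $1,\dots,n$ are distinct in $\mathbb F_p$. Therefore
$$\sum_i(s_i-1)^+\le\deg Q_0\le w(k-1)+\binom w2\le w\left(k-1+\frac{L-1}2\right).$$
Theorem 1 completes the proof. ∎
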